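# Closed subgroups of $\mathbb R^n$ and the algebraic K-theory of the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal S_n$ be the Chabauty space of closed subgroups of $\mathbb R^n$. We prove that $\mathcal S_n$ is a compact polyhedron, and that $\mathcal S_3$ is homotopy equivalent to the suspension of $SU(3)$. We prove that the inclusion $\mathcal S_n\to\mathcal S_{n+1}$ is $(n+1)$-connected, and that the union of the $\mathcal S_n$ is the infinite loop space of the cofibre of $K(\mathbb Z)\to ko$. This determines $\pi_i(\mathcal S_n)$ for $i\le n$ in terms of $K_*(\mathbb Z)$.

## 1. Introduction

The closed subgroups of $\mathbb R^n$ form a compact metrizable space $\mathcal S_n$, which compactifies the space of lattices $GL_n(\mathbb R)/GL_n(\mathbb Z)$. The space $\mathcal S_1$ is an interval. The best previous results on the topology of $\mathcal S_n$ are the following.

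- Hubbard and Pourezza [HP] proved in 1979 that $\mathcal S_2\cong S^4$.
- Kloeckner [Kl] proved that $\mathcal S_n$ is a simply connected Goresky–MacPherson stratified space. It is not a manifold for $n\ge3$.
- Cornulier [Co] deduced that $\dim\mathcal S_n=n^2$ and used this to study general locally compact abelian groups. He recorded as open the question whether $\mathcal S_n$ can be triangulated.

The lack of a global description for $n\ge3$ is stressed in [Kl] and [dlH]. To my knowledge, no homotopy group beyond $\pi_1$ had been determined for any $n\geq3$.

Let $\mathcal S_\infty=\bigcup_n\mathcal S_n$, with the colimit topology. Let $K(\mathbb Z)\to ko$ be the map from the algebraic K-theory spectrum of $\mathbb Z$ to connective real K-theory induced by $-\otimes\mathbb R$. Write $ko/K(\mathbb Z)$ for its cofibre.

**Theorem A.** *There is a weak homotopy equivalence*
$$\mathcal S_\infty\simeq\Omega^\infty\big(ko/K(\mathbb Z)\big).$$
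*The inclusion $\mathcal S_n\to\mathcal S_\infty$ is bijective on $\pi_i$ for $i\le n$ and surjective on $\pi_{n+1}$.*

**Theorem B.** *The space $\mathcal S_3$ is homotopy equivalent to the suspension $\Sigma SU(3)$.*

**Theorem C.** *Every $\mathcal S_n$ is homeomorphic to a compact semialgebraic set. It has a finite triangulation in which each $GL_n(\mathbb R)$-orbit is a union of open simplices.*

**Corollary D.**

1. *Every $\mathcal S_n$ is 3-connected. For $n\ge2$, the group $\pi_4(\mathcal S_n)$ is infinite cyclic, generated by the Hubbard–Pourezza sphere $\mathcal S_2$. The boundary map $\pi_4(\mathcal S_\infty)\to K_3(\mathbb Z)\cong\mathbb Z/48$ sends this sphere to a generator.*
2. *For $4\le i\le n$,*
$$\pi_i(\mathcal S_n)\cong\begin{cases}\mathbb Z& i\text{ even},\\ K_{i-1}(\mathbb Z)\otimes\mathbb Z[1/2]& i\text{ odd}.\end{cases}$$
*For example, $\pi_{23}(\mathcal S_n)\cong\mathbb Z/691$ for $n\ge23$.*
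3. *The Kummer–Vandiver conjecture holds if and only if $\pi_{4k+1}(\mathcal S_{4k+1})=0$ for all $k\ge1$.*

Thus $\mathcal S_n\simeq\Sigma SU(n)$ for $n\le3$. This pattern does not persist, since $H^*(\mathcal S_\infty;\mathbb Q)$ is a polynomial algebra on classes of degrees $4,6,8,\dots$. For every $n$ we express $\mathcal S_n$ as a finite homotopy colimit of homogeneous spaces (Proposition 4.2). We do not evaluate it completely for $n\geq4$, and we do not claim that the range in Theorem A is optimal.

**Sources of ideas.** The "cuts" of §4 are related to Kloeckner's decomposition of a subgroup at a given scale and to the Stuhler–Grayson filtration of a lattice [Gr]. Their use follows the pattern of the scanning arguments in [GRW]. In §5 we use a form of Waldhausen's relative $S_\bullet$-construction [Wa], and in §6 a form of Quillen's rank filtration [Q2]. The use of ternary forms in §7 is in the spirit of Soulé [So].

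Two results of a similar flavour to Theorem A are Clausen's cofibre sequence $K(\mathbb Z)\to K(\mathbb R)\to K(\mathrm{LCA})$ [Cl] and the model for unstable K-theory in [CJ]. Neither concerns the Chabauty topology, and neither is used here.

## 2. Conventions and standard facts

A sequence $H_j$ converges to $H$ in $\mathcal S_n$ if and only if both of the following hold:

- every point of $H$ is a limit of points $h_j\in H_j$;
- every accumulation point of a sequence $h_j\in H_j$ lies in $H$.

Write $H^\circ$ for the identity component of $H$ and $\langle H\rangle$ for its linear span. Then $H/H^\circ$ is a lattice in $\langle H\rangle/H^\circ$. The $GL_n(\mathbb R)$-orbits, or *strata*, are classified by $(\dim H^\circ,\dim\langle H\rangle)$. They are locally closed, so they carry the topology of homogeneous spaces.

We use three known facts.

**(F1)** The duality $H\mapsto H^*=\{x: x\cdot H\subset\mathbb Z\}$ is an $O(n)$-equivariant homeomorphism of $\mathcal S_n$ [Co, §3]. It exchanges the open set $D_n$ of discrete subgroups with the set of subgroups that span $\mathbb R^n$.

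**(F2)** Let $\lambda_i(H)\in[0,\infty]$ be the infimum of the $r$ such that $H$ contains $i$ linearly independent vectors of length less than $r$. The functions $\lambda_i$ are continuous [Kl, §2.2]. Hence $D_n$ is the open cone on the compact space
$$L_n=\{\lambda_1=1\}\cong(D_n\setminus\{0\})/\mathbb R_{>0}.$$

**(F3)** The Eisenstein series $g_2=60\sum z^{-4}$ and $g_3=140\sum z^{-6}$, summed over $z\in H\setminus0$, define a homeomorphism $D_2\to\mathbb C^2$ [HP; dlH, §IV.2]. In particular $L_2\cong S^3$.

Homology has integer coefficients unless stated otherwise. We write $H^{BM}_*$ for Borel–Moore homology of locally compact spaces. It has a long exact sequence for a closed subset and its complement, it vanishes on products $X\times[0,\infty)$, and it agrees with singular homology on compact ANRs.

## 3. Triangulation

*Proof of Theorem C.* Let $X$ be the set of triples $(k,a,u)$ such that

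- $k\in O(n)$;
- $a\in[0,\infty]^n$ and $a_i\le2a_{i+1}$ for all $i<n$;
- $u$ is upper unitriangular with $|u_{il}|\le1/2$ for $i<l$.

Identifying $[0,\infty]$ with $[0,1]$ by $t\mapsto t/(1+t)$ makes $X$ a compact semialgebraic set. Each $a$ has the form $(0^p,a',\infty^{n-q})$ with $a'\in(0,\infty)^{q-p}$. Regard $a'$ as a diagonal matrix, let $u'$ be the corresponding middle block of $u$, and put
$$\Phi(k,a,u)=k\big(\mathbb R^p\times a'u'\mathbb Z^{q-p}\times0\big).$$

Put $r=q-p$. The matrices $k'a'u'$ with $k'\in O(r)$ form a Siegel set $\mathfrak S_r\subset GL_r(\mathbb R)$. Reduction theory [Bo, §§1, 4] says that $\mathfrak S_r\,GL_r(\mathbb Z)=GL_r(\mathbb R)$, and that $\mathfrak S_r\gamma$ meets $\mathfrak S_r$ for only finitely many $\gamma\in GL_r(\mathbb Z)$. The first assertion, applied to $H/H^\circ$, shows that $\Phi:X\to\mathcal S_n$ is onto.

We next show that $\Phi$ is continuous. The points with all $a_i$ finite and positive are dense in $X$, so it suffices to consider a sequence of such points converging to an arbitrary $(k,a,u)$. We may take all the orthogonal factors to be $1$. The vectors of the $j$-th lattice have coordinates
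$$x_i=a_i^{(j)}\Big(m_i+\sum_{l>i}u^{(j)}_{il}m_l\Big),\qquad m\in\mathbb Z^n.$$
For a bounded sequence of such vectors, descending induction shows that eventually $m_i=0$ for $i>q$, and that $m_i$ is bounded for $p<i\le q$. So every accumulation point lies in $\Phi(1,a,u)$. Conversely, fix $m_{p+1},\dots,m_q$ and put $m_i=0$ for $i>q$. Choosing $m_p,\dots,m_1$ in turn, we can approximate any prescribed coordinates $x_p,\dots,x_1$ with errors at most $a_i^{(j)}\to0$. This proves continuity.

Two triples $(k,a,u)$ and $(\tilde k,\tilde a,\tilde u)$ have the same image exactly when

- they have the same $(p,q)$;
- $\tilde k^{-1}k$ is block diagonal, with middle block $k'$ say;
- $k'a'u'=\tilde a'\tilde u'\gamma$ for some $\gamma\in GL_r(\mathbb Z)$.

Only finitely many $\gamma$ can occur. Hence the closed equivalence relation defined by $\Phi$ is semialgebraic.

By Brumfiel's theorem [Br], the quotient of a compact semialgebraic set by a closed semialgebraic equivalence relation is a compact semialgebraic set, and the quotient map is semialgebraic. Here the quotient is $\mathcal S_n$, and the strata are images of semialgebraic sets. The semialgebraic triangulation theorem finishes the proof. ∎

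In particular $L_n$ is a compact ANR, being a retract of an open subset of $\mathcal S_n$.

## 4. A finite model

### 4.1 Cuts

For $H\in\mathcal S_n$ and a linear subspace $V$, put
$$\alpha(H,V)=\inf\{r>0: V\text{ is spanned by vectors of }H\cap V\text{ of length}<r\},$$
$$\beta(H,V)=\inf\{\operatorname{dist}(h,V):h\in H\setminus V\},$$
with $\inf\emptyset=\infty$. Call $V$ a *cut* of $H$ if $\alpha(H,V)<\beta(H,V)$.

If $\alpha<r<\beta$, then $V$ is the span of all vectors of $H$ of length less than $r$. So the cuts of $H$ are totally ordered by inclusion. Both $H^\circ$ and $\langle H\rangle$ are cuts.

Let $U_i$ be the set of subgroups having a cut of dimension $i$. The sets $U_0,\dots,U_n$ cover $\mathcal S_n$, and $U_0=D_n$.

**Lemma 4.1.** *The set $U_i$ is open. On $U_i$, the $i$-dimensional cut $V$ and the closed subgroups $H\cap V$ and $H+V$ depend continuously on $H$. Locally, $\alpha(H,V)$ is bounded above and $\beta(H,V)$ is bounded away from zero.*

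*Proof.* Let $H_j\to H\in U_i$, and choose $\alpha(H,V)<r<r'<\beta(H,V)$. Take a basis of $V$ consisting of vectors of $H$ of length less than $r$, and approximate it by vectors of $H_j$. Their spans $V^j$ converge to $V$. For large $j$ we have $\alpha(H_j,V^j)\le r$, and every point of $V^j$ is within $nr$ of $H_j\cap V^j$.

Suppose that for infinitely many $j$ there is $h_j\in H_j$ with $0<\operatorname{dist}(h_j,V^j)\le r'$. Passing to a multiple, we may assume that this distance lies in $[r'/2,r']$. Subtracting an element of $H_j\cap V^j$, we may assume that $h_j$ is bounded. An accumulation point then contradicts $r'<\beta(H,V)$. So $\beta(H_j,V^j)\ge r'$ for large $j$, and $V^j$ is a cut of $H_j$.

If $h_j\in H_j$ converges to a point of $V$, it follows that $h_j\in V^j$ eventually. Hence $H_j\cap V^j\to H\cap V$. A bounded sequence in $H_j+V^j$ is a sum of bounded sequences in $H_j$ and in $V^j$. Hence $H_j+V^j\to H+V$. ∎

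### 4.2 A simplicial space

Let $Y_p(n)$ be the set of tuples $(H;V_0\subset\dots\subset V_p)$ in $\mathbb R^n$ in which $H$ is a closed subgroup and
$$V_0=H^\circ,\qquad V_p=\langle H\rangle,\qquad V_l=\langle H\cap V_l\rangle\ \text{ for all }l.$$
The inclusions need not be strict. Equivalently, such a tuple is a flag together with a lattice in $V_p/V_0$ for which every $V_l/V_0$ is rational.

The group $GL_n(\mathbb R)$ is transitive on the tuples with given dimensions. We topologize $Y_p(n)$ as the disjoint union of these homogeneous spaces. For a monotone map $\theta:[q]\to[p]$, put
$$\theta^*(H;V_\bullet)=\big((H\cap V_{\theta(q)})+V_{\theta(0)};\ V_{\theta(0)}\subset\dots\subset V_{\theta(q)}\big).\tag{1}$$
These maps are equivariant, hence continuous, and they make $Y_\bullet(n)$ a simplicial space.

The nondegenerate simplices form the components $Y_I$, where $I\subset\{0,\dots,n\}$ is the nonempty set of dimensions of a strict flag. Faces of nondegenerate simplices are nondegenerate. So $|Y_\bullet(n)|$ is glued from the spaces $Y_I\times\Delta^I$, and it is the homotopy colimit of the $Y_I$.

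Put $U_I=\bigcap_{i\in I}U_i$. For $H\in U_I$, let $V_0\subset\dots\subset V_p$ be its cuts with dimensions in $I$, and put
$$\rho(H)=(H\cap V_p)+V_0,\qquad \pi_I(H)=(\rho(H);V_\bullet)\in Y_I.$$

**Proposition 4.2.** *The maps $\pi_I:U_I\to Y_I$ are weak equivalences. They are compatible with passing to subsets of $I$ and with the inclusions $\mathbb R^n\subset\mathbb R^{n+1}$. Consequently*
$$\mathcal S_n\simeq\operatorname{hocolim}_I Y_I=|Y_\bullet(n)|,$$
*naturally in $n$.*

*Proof.* The compatibilities follow from (1). Given the first assertion, the last is the nerve theorem for the open cover $(U_i)$ [Ha, §4.G]. We prove the first assertion in two steps.

Let $Y_I'\subset Y_I$ be the set of tuples in which every $V_l$ is a cut of $H$. It is open, since the inequalities $\alpha<\beta$ persist under elements of $GL_n(\mathbb R)$ close to $1$. The map forgetting the flag is an open map from $Y_I$ to a stratum, and it is injective on $Y'_I$. So it identifies $Y_I'$ with the intersection of $U_I$ and that stratum. Passing from $H$ to $\rho(H)$ does not increase any $\alpha(H,V_l)$ or decrease any $\beta(H,V_l)$. By Lemma 4.1, $\rho$ is therefore a continuous retraction $U_I\to Y_I'$.

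Given a flag and numbers $0<c_0\le\dots\le c_{p+1}$, let $g_c$ act by the scalar $c_l$ on $V_l\cap V_{l-1}^\perp$, where $V_{-1}=0$ and $V_{p+1}=\mathbb R^n$. Then
$$\alpha(g_cH,V_l)\le c_l\,\alpha(H,V_l),\qquad\beta(g_cH,V_l)\ge c_{l+1}\,\beta(H,V_l).\tag{2}$$

*Step 1: $Y_I'\to Y_I$ is a weak equivalence.* Take $c_l=e^{lt}$ with $t\geq0$. This gives a semiflow on $Y_I$ that preserves $Y_I'$. On $Y_I$ we always have $\alpha<\infty$ and $\beta>0$, so by (2) every point eventually enters $Y_I'$. Since $Y'_I$ is open, so does every compact set. Hence the relative homotopy groups vanish.

*Step 2: $\rho$ is a deformation retraction.* Take $c=(s,1,\dots,1,s^{-1})$ with $0<s\le1$, which means $c=(s,s^{-1})$ when $p=0$. By (2) this gives a deformation $H\mapsto H(s)$ of $U_I$, and it fixes $Y_I'$. We claim that setting $H(0)=\rho(H)$ extends it continuously.

Let $H_j\to H$ in $U_I$ and let $s_j\to0$ with $s_j>0$. By Lemma 4.1, the vectors of $H_j(s_j)$ outside $V_p(H_j)$ have lengths tending uniformly to infinity. The remaining vectors form an $O(s_j)$-dense subset of $\rho(H_j)$. Since $\rho(H_j)\to\rho(H)$, we get $H_j(s_j)\to\rho(H)$. ∎

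## 5. The stable space

We prove the first assertion of Theorem A. By Proposition 4.2, $\mathcal S_\infty\simeq|Y_\bullet(\infty)|$.

Consider the following four simplicial groupoids. Their sets of objects are discrete, and their automorphism groups carry the Lie group topology.

- $\mathcal Y_p$ consists of tuples $(H;V_0\subset\dots\subset V_p)$ as in §4.2, where now $V_p$ is an abstract finite-dimensional real vector space. The simplicial operators are given by (1).
- $\mathcal F_p$ consists of flags $V_0\subset\dots\subset V_p$ of finite-dimensional real vector spaces.
- $\mathcal P_p$ consists of flags $0=M_0\subset\dots\subset M_p$ of summands of a finitely generated free abelian group $M_p$, with chosen subquotients. This is Waldhausen's $S_\bullet$-construction.
- $\mathcal V_p$ is the same construction for real vector spaces.

**Lemma 5.1.** $|B\mathcal Y_\bullet|\simeq|Y_\bullet(\infty)|$.

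*Proof.* Let $\widetilde{\mathcal Y}_p$ be the topological groupoid of objects of $\mathcal Y_p$ equipped with a linear embedding $V_p\to\mathbb R^\infty$, where the embeddings carry their usual topology. Restriction of embeddings makes it simplicial. Forgetting the embedding, or taking its image, gives simplicial maps
$$B\mathcal Y_p\longleftarrow B\widetilde{\mathcal Y}_p\longrightarrow Y_p(\infty).$$
The first is a weak equivalence because $\operatorname{Emb}(V_p,\mathbb R^\infty)$ is contractible. On the component of an object $y$, the second is the map from the homotopy quotient of $\operatorname{Emb}(V_p,\mathbb R^\infty)$ by $\operatorname{Aut}(y)$ to the ordinary quotient. This is a weak equivalence because the closed subgroup $\operatorname{Aut}(y)\subset GL(V_p)$ acts principally. ∎

There is a square
$$\begin{array}{ccc}\mathcal Y_\bullet&\longrightarrow&\mathcal F_\bullet\\ \downarrow&&\downarrow\\ \mathcal P_\bullet&\xrightarrow{\ \otimes\mathbb R\ }&\mathcal V_\bullet.\end{array}\tag{3}$$
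The top map forgets $H$. The left map takes the subquotients $(H\cap V_j)/(H\cap V_i)$, and the right map takes the subquotients $V_j/V_i$. The square commutes through the canonical isomorphisms
$$\big((H\cap V_j)/(H\cap V_i)\big)\otimes\mathbb R\cong V_j/V_i.$$
All of this is compatible with direct sums. So the classifying spaces form a square of simplicial $E_\infty$-spaces.

We use two standard properties of group completion [Se, GGN]. It is a left adjoint from $E_\infty$-spaces to connective spectra, so it commutes with homotopy geometric realization. Also, a connected $E_\infty$-space is the infinite loop space of its group completion.

Fix $p$. Recording $V_0$ together with the vertical maps of (3) gives symmetric monoidal functors
$$\mathcal Y_p\to\mathcal F_0\times\mathcal P_p,\qquad\mathcal F_p\to\mathcal F_0\times\mathcal V_p.$$
Both are bijective on isomorphism classes. On automorphism groups, both are split surjections with contractible kernel $\operatorname{Hom}(V_p/V_0,V_0)$. So both induce equivalences of classifying spaces.

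The group completion of $B\mathcal F_0\simeq\coprod_kBO(k)$ is $ko$. Thus, in simplicial degree $p$, the group completion of (3) has the form
$$\begin{array}{ccc}ko\oplus P&\xrightarrow{1\oplus f}&ko\oplus Q\\ \downarrow&&\downarrow\\ P&\xrightarrow{\ f\ }&Q,\end{array}$$
where the vertical maps are projections. This is a pushout of spectra. Realization preserves pushouts, so the group completions of the four realizations of (3) form a pushout of spectra, and hence a pullback.

We identify the corners.

- The space $|B\mathcal F_\bullet|$ is contractible, by the extra degeneracy that puts $0$ at the start of a flag.
- The space $|B\mathcal P_\bullet|$ has spectrum $\Sigma K(\mathbb Z)$ [Wa, §§1.3, 1.9].
- We have $B\mathcal V_p\simeq(B\mathcal V_1)^p$, so $|B\mathcal V_\bullet|$ is the bar construction on $\coprod_kBO(k)$. Its spectrum is $\Sigma ko$.

Therefore the spectrum of $|B\mathcal Y_\bullet|$ is
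$$\operatorname{fib}\big(\Sigma K(\mathbb Z)\to\Sigma ko\big)\simeq ko/K(\mathbb Z).$$
Finally, $|B\mathcal Y_\bullet|$ is connected, because a lattice in $V$ is a 1-simplex from $0$ to $V$. Hence $\mathcal S_\infty\simeq\Omega^\infty(ko/K(\mathbb Z))$. ∎

## 6. Stability

**Proposition 6.1.** *For $w\ge1$, we have $\tilde H_i(L_w)=0$ for $i\le w-1$. Equivalently, $H_i^{BM}(D_w)=0$ for $i\le w$.*

*Proof.* The space $L_1$ is a point, so let $w\ge2$. The open sets $U_0\cap U_i$ with $1\le i\le w$ cover $D_w\setminus\{0\}\simeq L_w$. By Proposition 4.2, naturally in $w$,
$$L_w\simeq N(w):=\operatorname{hocolim}_{\emptyset\ne J\subset\{1,\dots,w\}}Y_{\{0\}\cup J}.$$

The inclusion $L_w\to L_{w+1}$ is null-homotopic. Indeed, consider $sH\oplus t\mathbb Ze_{w+1}$, where a discrete group scaled by $\infty$ means $0$. First move $t$ from $\infty$ to $1$ with $s=1$, and then move $s$ from $1$ to $\infty$. So $N(\infty)=\bigcup_wN(w)$ is acyclic, and
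$$\tilde H_{i-1}(L_w)\cong H_i(N(\infty),N(w)).$$

Filter $N(w)$ by $k=\max J$. Let $\mathcal T_k$ be the Tits building of nonzero proper subspaces of $\mathbb Q^k$. Let $C\mathcal T_k$ be the cone on it obtained by allowing $\mathbb Q^k$ itself. Put $\operatorname{Emb}_k(w)=\operatorname{Emb}(\mathbb R^k,\mathbb R^w)$. The $k$-th stage of the filtration is obtained by attaching the pair
$$\operatorname{Emb}_k(w)\times_{GL_k(\mathbb Z)}(C\mathcal T_k,\mathcal T_k).$$
The first stage is homotopy equivalent to $\mathbb{RP}^{w-1}$.

By the Solomon–Tits theorem, $H_*(C\mathcal T_k,\mathcal T_k)$ is concentrated in degree $k-1$, where it is the Steinberg module $\mathrm{St}_k$. So the homology of the $k$-th graded piece of $(N(\infty),N(w))$ is computed by a spectral sequence with terms
$$H_s\big(GL_k(\mathbb Z);\ \mathrm{St}_k\otimes H_t(\operatorname{Emb}_k(\infty),\operatorname{Emb}_k(w))\big)\tag{4}$$
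in total degree $s+t+k-1$. For $k\le w$ the space $\operatorname{Emb}_k(w)$ is $(w-k-1)$-connected. Hence, for every $k$, the term (4) vanishes unless $t\ge w-k+1$. In total degree at most $w$, only terms with $s=0$ can be nonzero.

For $k\ge2$, the terms with $s=0$ vanish too. Since $SL_k(\mathbb R)$ is connected, $SL_k(\mathbb Z)$ acts trivially on the second tensor factor. So it suffices to recall why $\mathrm{St}_k$ has no $SL_k(\mathbb Z)$-coinvariants, a fact due to Lee and Szczarba. By Ash–Rudolph [AR], $\mathrm{St}_k$ is generated by the apartment classes $[v_1,\dots,v_k]$ of bases of $\mathbb Z^k$. These classes do not depend on the signs of the $v_i$, so they all have the same image $x$ in the coinvariants. The relation
$$[v_1,v_2,\dots]=[v_1,v_1+v_2,\dots]+[v_1+v_2,v_2,\dots]$$
gives $x=2x$, so $x=0$.

It follows that $H_i(\mathbb{RP}^\infty,\mathbb{RP}^{w-1})\to\tilde H_{i-1}(L_w)$ is onto for $i\le w$. So $\tilde H_i(L_w)=0$ for $i<w-1$, and $\tilde H_{w-1}(L_w)$ is generated by the class of
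$$\sigma:S^{w-1}\to L_w,\qquad v\mapsto\mathbb Zv.$$

It remains to show that $\sigma$ is null-homotopic. Write the points of $S^{w-1}$ as $\cos\theta\,e_1+\sin\theta\,v$, with $\theta\in[0,\pi]$ and $v$ a unit vector orthogonal to $e_1$. The loop $\theta\mapsto\mathbb Z(\cos\theta,\sin\theta)$ in $L_2\cong S^3$ contracts relative to its endpoints. Transport one such contraction by the isometric embeddings $(x,y)\mapsto xe_1+yv$. The result is a null-homotopy of $\sigma$. ∎

*End of the proof of Theorem A.* Filter $\mathcal S_n$ by the closed sets $\{\dim\langle H\rangle\le w\}$. The locus $\dim\langle H\rangle=w$ is a fibre bundle over $\operatorname{Gr}_w(\mathbb R^n)$, and by (F1) its fibre is $D_w$. Using Schubert cells, we obtain a finite filtration of $\mathcal S_n$ by closed sets whose successive differences are
$$e\times D_w,\qquad e\text{ an open cell of }\operatorname{Gr}_w(\mathbb R^n).\tag{5}$$

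The pieces of $\mathcal S_{n+1}\setminus\mathcal S_n$ have $w\ge1$ and $\dim e\ge n+1-w$. By Proposition 6.1, their Borel–Moore homology vanishes in degrees at most $n+1$. So $H_i(\mathcal S_{n+1},\mathcal S_n)=0$ for $i\le n+1$. Both spaces are simply connected [Kl], so the pair is $(n+1)$-connected by the relative Hurewicz theorem. ∎

## 7. Dimension three

Let $G\subset SO(3)$ be the rotation group of the cube, of order 24. Let $G'\subset G$ be the stabilizer of the third coordinate axis, a dihedral group of order 8.

If a finite subgroup $\Pi\subset SO(3)$ contains a Klein four-group, then
$$H_i(SO(3)/\Pi)=\mathbb Z,\ \Pi^{ab},\ 0,\ \mathbb Z\qquad(i=0,1,2,3).\tag{6}$$
Indeed, $-1$ is a commutator in the preimage of $\Pi$ in $S^3$, which gives $H_1$. The rest is Poincaré duality.

### 7.1 The link $L_3$

Call a lattice *indecomposable* if it is not an orthogonal direct sum of two nonzero subgroups. By Eichler's theorem, the decomposition of a Euclidean lattice into indecomposable orthogonal summands is unique.

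Let $W\subset L_3$ be the set of indecomposable lattices of rank 3, up to scaling. Its complement $Z$ consists of the groups $H'\oplus H''$ with $H'\subset P$ and $H''\subset P^\perp$ for some plane $P$. The set $Z$ is the image of a compact space of triples $(P,H',H'')$, so it is closed. Thus $W$ is an open subset of $SL_3(\mathbb R)/SL_3(\mathbb Z)$, and it is an orientable 8-manifold.

**Lemma 7.1.** *The nonzero cohomology groups of $W$ are $H^0=\mathbb Z$, $H^3=\mathbb Z$ and $H^4=\mathbb Z/3$. A generator of $H^3(W)$ takes the value $\pm24$ on an orbit map $SO(3)\to W$.*

*Proof.* We use the Selling–Voronoi reduction of ternary forms [CS]. Regard $\mathbb Z^3$ as $\mathbb Z^4/\mathbb Z(1,1,1,1)$. The positive definite forms are tiled, face to face, by the translates under $\Gamma=SL_3(\mathbb Z)$ of the simplicial cone
$$\Big\{\sum_{1\le i<j\le4}p_{ij}(x_i-x_j)^2:\ p_{ij}\ge0\Big\}.$$
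The faces of this cone correspond to subgraphs of the complete graph on four vertices. Its stabilizer $G_1\subset\Gamma$ is the symmetric group on the vertices.

The positive definite open faces correspond to connected spanning subgraphs. Trees, and triangles with a pendant edge, give decomposable forms. By reduction of binary forms, every decomposable form is equivalent to one of these. The three remaining types are the 4-cycle, the 4-cycle with a chord, and the complete graph. They are distinguished from the earlier types by the linear dependencies among the forms $x_i-x_j$. So the set $\mathcal I$ of indecomposable forms is the union of the open cones of these three types.

As the complement of a subcomplex, $\mathcal I$ retracts equivariantly onto the order complex of the poset of these cones. A 4-cycle with a chord contains a unique 4-cycle. Deleting the chord is an equivariant order-preserving retraction of the poset, and it sends each cone to one of its faces. So $\mathcal I$ is equivariantly homotopy equivalent to the incidence graph $\mathcal G$ of 4-cycle cones and top-dimensional cones.

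The group $\Gamma$ is transitive on the edges of $\mathcal G$. The four linear forms of a 4-cycle generate the dual lattice, subject to the single relation that their sum is zero. So the stabilizer $G_2$ of a 4-cycle cone is the symmetric group on its four edges. The edge stabilizer $G_{12}$ is the dihedral group of the square, of order 8.

The map $g\mapsto(g,g^Tg)$, from $\{g\in SL_3(\mathbb R):g^Tg\in\mathcal I\}$ to $SL_3(\mathbb R)\times\mathcal I$, is equivariant and is a homotopy equivalence. The group $\Gamma$ acts freely and properly on both sides. Hence $W\simeq SL_3(\mathbb R)\times_\Gamma\mathcal G$, which is the double mapping cylinder of
$$SL_3(\mathbb R)/G_1\longleftarrow SL_3(\mathbb R)/G_{12}\longrightarrow SL_3(\mathbb R)/G_2.$$
The homology of these three spaces is given by (6). On $H_1$, the map $(\mathbb Z/2)^2\to\mathbb Z/2\oplus\mathbb Z/2$ records the signs of the permutations of the vertices and of the edges of a square. It is an isomorphism. On $H_3$, both maps have degree 3.

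By Mayer–Vietoris, the only reduced homology of $W$ is $H_3(W)=\mathbb Z^2/\mathbb Z(3,-3)\cong\mathbb Z\oplus\mathbb Z/3$. An orbit map represents $(24,0)$. The lemma follows by universal coefficients. ∎

**Lemma 7.2.** *The reduced homology of $L_3$ is $\mathbb Z$ in degrees 5 and 8, and zero otherwise. In those two degrees, the restriction $H_i(L_3)\to H_i^{BM}(W)$ is an isomorphism.*

*Proof.* Let $R\subset Z$ be the closed set of groups having an orthogonal basis. A point of $Z\setminus R$ determines its plane $P$, and $H'$ is then an indecomposable lattice in $P$. Normalize the covolume of $H'$. The group $H''$ is still an arbitrary point of $D_1\cong[0,\infty)$. So $Z\setminus R$ is a product with $[0,\infty)$, and $H^{BM}_*(Z)=H^{BM}_*(R)$.

Consider the surjection
$$SO(3)\times_G\Delta^2\to R,\qquad(k,t)\mapsto k\Big(\bigoplus_it_i^{-1}\mathbb Ze_i\Big),$$
where $0^{-1}\mathbb Z=0$. It is injective except over the vertices of $\Delta^2$, where it is the projection $SO(3)/G'\to\mathbb{RP}^2$. So $R$ is the homotopy pushout of
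$$SO(3)/G\longleftarrow SO(3)/G'\longrightarrow\mathbb{RP}^2.$$
On $H_1$, these two maps are distinct nontrivial characters of $G'$: one has a Klein four-group as kernel, and the other has a cyclic kernel. On $H_3$, the left map has degree 3. So the only reduced homology of $R$ is $H_3(R)=\mathbb Z/3$, generated by the orbit $SO(3)/G$ of $\mathbb Z^3$.

This class dies in $L_3$. Let $C_3\subset G$ be the group of rotations about $(1,1,1)$. Stretch the plane orthogonal to $(1,1,1)$ by a factor tending to infinity. This gives a path of $C_3$-fixed points of $L_3$ from $\mathbb Z^3$ to $\mathbb Z(1,1,1)$. Hence the orbit map $SO(3)/C_3\to L_3$ is homotopic to a map factoring through $\mathbb{RP}^2$. Its class is therefore zero. But this class is 8 times our generator, and 8 is prime to 3.

By Lemma 7.1 and Poincaré duality, $H_i^{BM}(W)$ is $\mathbb Z$ for $i=5,8$, is $\mathbb Z/3$ for $i=4$, and is zero otherwise. The long exact sequence for $Z\subset L_3$ contains
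$$0\to H_4(L_3)\to\mathbb Z/3\to\mathbb Z/3\xrightarrow{\,0\,}H_3(L_3)\to0.$$
So $H_3(L_3)=H_4(L_3)=0$. The rest of the sequence gives the other assertions. ∎

### 7.2 The homology of $\mathcal S_3$

Let $C\subset T\subset\mathcal S_3$ be the sets of subgroups contained in a line and in a plane, respectively. They are subpolyhedra by Theorem C. The space $C$ is a cone on $\mathbb{RP}^2$, so it is contractible.

Applying duality within each plane and then (F3) identifies $E=T\setminus C$ with a vector bundle
$$E=E_4\oplus E_6\longrightarrow\operatorname{Gr}_2(\mathbb R^3)=\mathbb{RP}^2.$$
Here $E_m$ is associated to the tautological plane bundle by the two-dimensional representation of $O(2)$ of weight $m$. The zero section consists of the planes themselves. The nonzero points of $E_4$ are the square lattices in planes.

Let $x$ generate $H^1(\mathbb{RP}^2;\mathbb F_2)$. We have $w_1(E_m)=x=w_1(\mathbb{RP}^2)$, so $E_m$ has an integer twisted Euler number. The pullback of $E_m$ to $S^2$ is $(TS^2)^{\otimes\pm m}$, with Euler number $\pm2m$. Hence
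$$e(E_m)=\pm m,\qquad w(E)=(1+x)^2=1+x^2.\tag{7}$$

Thus $E$ is orientable, and $T\simeq T/C$ is its Thom space. The reduced homology of $T$ is $H_4(T)=\mathbb Z$ and $H_5(T)=\mathbb Z/2$. Since $w_2(E)\neq0$, the operation $Sq^2$ is nonzero on the Thom class.

**Lemma 7.3.** *The map $H_5(T;\mathbb F_2)\to H_5(\mathcal S_3;\mathbb F_2)$ is zero.*

*Proof.* The source is $\mathbb F_2$, so it suffices to find a nonzero class in it that bounds in $\mathcal S_3$.

Consider the $G$-invariant lattices $\Lambda_0=\mathbb Z^3$ and $\Lambda_1=\{m\in\mathbb Z^3:m_1+m_2+m_3\text{ even}\}$. The maps $a\mapsto\operatorname{diag}(a)\Lambda_\nu$ extend continuously to $[0,\infty]^3$. To get the value at $a$, intersect $\Lambda_\nu$ with the hyperplanes $m_i=0$ for which $a_i=\infty$, scale the other coordinates, and add the axes for which $a_i=0$. We obtain maps
$$f_0,f_1:M=SO(3)\times_G[0,\infty]^3\to\mathcal S_3.$$

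The space $M$ is a compact 6-manifold. Its boundary is the union of the part $M_0$ where some $a_i=0$ and the part $M_\infty$ where some $a_i=\infty$. The maps $f_0$ and $f_1$ agree on $M_0$, because both lattices project onto $\mathbb Z^2$ in each coordinate plane. Both send $M_\infty$ into $T$. So
$$z=f_0[M_\infty]+f_1[M_\infty]$$
is a mod 2 cycle in $T$ that bounds in $\mathcal S_3$. The rank 2 lattices on $z$ are the rectangular ones, from $f_0$, and the rhombic ones, from $f_1$.

Now form a loop in the 6-manifold $E$. First run through the lattices
$$\mathbb Z(1,0,0)+\mathbb Z(s,2,0),\qquad-\tfrac14\le s\le\tfrac14.$$
Then rotate through the angle $\pi$ about the first axis, which returns us to the starting lattice. The only lattice on this loop with a mirror symmetry within its plane is the one with $s=0$. It is rectangular and not rhombic. Near it, $z$ is the hypersurface on which the two basis vectors are orthogonal, with multiplicity one. So the loop meets $z$ exactly once, transversally. Hence $z\neq0$ in $H_5^{BM}(E;\mathbb F_2)=H_5(T;\mathbb F_2)$. ∎

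By (F1) and Lemma 7.2, the group $H_i(\mathcal S_3,T)\cong H_i^{BM}(D_3)$ is $\mathbb Z$ for $i=6,9$, and zero otherwise. So $H_5(T)\to H_5(\mathcal S_3)$ is onto, with integer or with mod 2 coefficients. Lemma 7.3 therefore gives $H_5(\mathcal S_3;\mathbb F_2)=0$. Since $H_5(\mathcal S_3)$ is a quotient of $\mathbb Z/2$, it vanishes as well. The long exact sequence of the pair now gives the following.

**Proposition 7.4.** *The reduced homology of $\mathcal S_3$ is $\mathbb Z$ in degrees 4, 6 and 9, and zero otherwise. Moreover:*

- *the maps $H_4(T)\to H_4(\mathcal S_3)$ and $H_9(\mathcal S_3)\to H_9(\mathcal S_3,T)$ are isomorphisms;*
- *the map $H_6(\mathcal S_3)\to H_6(\mathcal S_3,T)$ is injective, with image of index 2;*
- *$Sq^2$ is nonzero on $H^4(\mathcal S_3;\mathbb F_2)$.*

### 7.3 Proof of Theorem B

We have $\lambda_2^{-1}(\infty)=C$ and $\lambda_2^{-1}(0)=C^*$. These are disjoint contractible subpolyhedra. Put $A=\lambda_2^{-1}(1)$. Scaling gives
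$$\mathcal S_3\setminus(C\cup C^*)\cong A\times\mathbb R_{>0}.$$
So $A$ is a compact ANR. Collapsing $C$ and $C^*$ to two points shows that $\mathcal S_3\simeq\Sigma A$.

By Proposition 7.4, $\tilde H^*(A)$ is free on classes $x_3,x_5,x_8$ of the indicated degrees, and $Sq^2x_3=x_5$ modulo 2. We claim that
$$x_3x_5=\pm x_8.\tag{8}$$

We first evaluate $x_3$ on an orbit. The total space of $E_4$ is an orientable 4-manifold, closed in $E$. The Thom class of $E$ takes the value $e(E_6)=\pm6$ on it, by (7). So $[E_4]$ is 6 times a generator of $H_4^{BM}(E)=H_4(T)=H_4(\mathcal S_3)$. Its restriction to $A\times\mathbb R_{>0}$ is $(SO(3)/G')\times\mathbb R_{>0}$, where $SO(3)/G'$ is the orbit of $\mathbb Z^2\times0$. Thus $x_3$ takes the value $\pm6\cdot8=\pm48$ on the corresponding orbit map $SO(3)\to A$. Since $A$ is path-connected, the same holds for every orbit map.

Regard $W$ as an open subset of $A$, by rescaling. By Lemma 7.1,
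$$x_3|_W\text{ is twice a generator of }H^3(W).\tag{9}$$

The set $W\times\mathbb R_{>0}$ of all indecomposable lattices is invariant under duality. So by Lemma 7.2, the restriction $H_i(\mathcal S_3,T)\to H_i^{BM}(W\times\mathbb R_{>0})$ is an isomorphism for $i=6,9$. Proposition 7.4 then has two consequences:

- a generator $[A]$ of $H_8(A)$ restricts to a fundamental class $[W]$;
- the restriction $H_5(A)\to H_5^{BM}(W)\cong\mathbb Z$ is injective, with image of index 2.

The class $x_3\frown[A]$ restricts to $x_3|_W\frown[W]$. By (9) and Poincaré duality, this is twice a generator. So $x_3\frown[A]$ generates $H_5(A)$, which proves (8).

Since $H_1(A)=0$, the plus construction gives a homology isomorphism $A\to A^+$ with $A^+$ simply connected. By [Ha, §4.C], $A^+\simeq S^3\cup e^5\cup e^8$. As $Sq^2x_3\ne0$, its 5-skeleton is $\Sigma\mathbb{CP}^2$, which is also the 5-skeleton of $SU(3)$.

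We have $\pi_7(SU(3))=0$ [MT], so the inclusion of this skeleton extends to a map $A^+\to SU(3)$. The map is an isomorphism on $H^3$ and $H^5$. The ring $H^*(SU(3))$ is exterior on classes of degrees 3 and 5, so by (8) the map is also an isomorphism on $H^8$. Hence $\Sigma A\to\Sigma SU(3)$ is a homology isomorphism between simply connected spaces of CW type. It is therefore a homotopy equivalence. ∎

## 8. Proof of Corollary D

Theorem A gives a long exact sequence
$$\cdots\to K_i(\mathbb Z)\to\pi_iko\to\pi_i\mathcal S_\infty\to K_{i-1}(\mathbb Z)\to\pi_{i-1}ko\to\cdots.\tag{10}$$
Let $d_k$ be the denominator of $B_{2k}/4k$, where $B_{2k}$ is the Bernoulli number. It is even. For $i\ge2$ the groups in (10) are as follows [We, §VI.10], where $i=4k-1$ in columns 3 and 7.

| $i \bmod 8$ | 0 | 1 | 2 | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|---|---|---|
| $K_i(\mathbb Z)$ | odd | $\mathbb Z\oplus\mathbb Z/2$ | $\mathbb Z/2\,\oplus$ odd | $\mathbb Z/2d_k$ | odd | $\mathbb Z$ | odd | $\mathbb Z/d_k$ |
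| $\pi_iko$ | $\mathbb Z$ | $\mathbb Z/2$ | $\mathbb Z/2$ | 0 | $\mathbb Z$ | 0 | 0 | 0 |

Here "odd" means a finite group of odd order.

**Part 2.** The unit $\mathbb S\to ko$ factors through $K(\mathbb Z)$. In degrees $i\equiv1,2\pmod 8$, Adams [Ad] constructed elements of order 2 in $\pi_i\mathbb S$ with nonzero image in $\pi_iko$. So $K_i(\mathbb Z)\to\pi_iko$ is split surjective in those degrees. The sequence (10) and the table now give the stated groups whenever $4\nmid i$.

For $i=4k$ we get an extension
$$0\to\mathbb Z\to\pi_{4k}\mathcal S_\infty\to K_{4k-1}(\mathbb Z)\to0.$$
It is classified by a homomorphism $e:K_{4k-1}(\mathbb Z)\to\mathbb Q/\mathbb Z$, and its middle term is infinite cyclic exactly when $e$ is injective.

Pulling the extension back to $\pi_{4k-1}\mathbb S$ gives the corresponding extension for $ko/\mathbb S$. That extension is classified, up to sign, by Adams' real $e$-invariant. The image of the $J$-homomorphism in $\pi_{4k-1}\mathbb S$ is cyclic of order $d_k$, and the real $e$-invariant is injective on it [Ad, Q1]. So $e$ is injective on the subgroup of order $d_k$ of the cyclic group $K_{4k-1}(\mathbb Z)$. Since $d_k$ is even, this subgroup contains every element of prime order. Hence $e$ is injective.

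The stability assertion of Theorem A transfers these groups to $\mathcal S_n$ for $n\geq i$. The example uses $K_{22}(\mathbb Z)\cong\mathbb Z/691$ [We, §VI.10].

**Part 1.** Consider the pieces (5) of $\mathcal S_n\setminus\mathcal S_2$, for $n\geq2$. None of them has Borel–Moore homology in degrees at most 4:

- for $w=1$, because $D_1\cong[0,\infty)$;
- for $w=2$, because $D_2\cong\mathbb R^4$ and $\dim e\ge1$;
- for $w=3$, by Lemma 7.2;
- for $w\ge4$, by Proposition 6.1.

So the pair $(\mathcal S_n,\mathcal S_2)$ is 4-connected. As $\mathcal S_2\cong S^4$, the space $\mathcal S_n$ is 3-connected, and the maps
$$\mathbb Z=\pi_4\mathcal S_2\to\pi_4\mathcal S_n\to\pi_4\mathcal S_\infty\cong\mathbb Z$$
are surjective. They are therefore isomorphisms. The boundary map to $K_3(\mathbb Z)$ is onto because $\pi_3ko=0$.

**Part 3.** For $k\geq1$ the group $K_{4k}(\mathbb Z)$ has odd order, so Part 2 gives $\pi_{4k+1}(\mathcal S_{4k+1})\cong K_{4k}(\mathbb Z)$. By Kurihara's theorem, combined with the now proved Quillen–Lichtenbaum conjecture, the Kummer–Vandiver conjecture is equivalent to the vanishing of all these groups [Ku; We, §VI.10]. ∎
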